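\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=28mm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{thmA}{THEOREM A}
\newtheorem*{thmB}{THEOREM B}

\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Syl}{\operatorname{Syl}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\OO}{\mathcal O}
\newcommand{\GG}{\mathcal G}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\bH}{\mathbf H}
\newcommand{\bC}{\mathbf C}
\newcommand{\nor}{\unlhd}
\newcommand{\step}[1]{\medskip\noindent\emph{Step #1.}}

\begin{document}

\title{Nilpotent Blocks, Almost $p$-Rational Characters and Degrees}
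\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lyons, Mart\'inez, Navarro and Tiep conjectured that their criterion for a normal $p$-complement extends from principal blocks to all blocks: a $p$-block should be nilpotent exactly when its almost $p$-rational characters of height zero have equal degrees. We prove this for every finite group and every prime $p\ge 5$. The primes $2$ and $3$ are left open. For all primes, we also remove the irreducibility hypothesis from their restriction theorem for principal blocks of almost simple groups, and we prove a ``going up'' counterpart.
\end{abstract}

\maketitle

\section{Introduction}

Very few character degrees are needed to decide whether a finite group $G$ has a normal $p$-complement. Write $B_0(G)$ for the principal $p$-block and $\QQ_p$ for the $p$-th cyclotomic field. Refining theorems of Thompson and of Navarro and Tiep \cite{NT}, the paper \cite{LMNT} studies the following criterion: $G$ has a normal $p$-complement if and only if every $\QQ_p$-valued irreducible character of $p'$-degree in $B_0(G)$ is linear. Theorems D and E of \cite{LMNT} prove this for $p=2$ and reduce it to simple groups for odd $p$. Ruhstorfer and Schaeffer Fry \cite{RS} have since completed the proof.

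What about other blocks? There the normal $p$-complement is replaced by nilpotency in the sense of Brou\'e and Puig \cite{BP}. A block may have no $\QQ_p$-valued character. However, it always has a height zero character which is \emph{almost $p$-rational}, meaning that its conductor is not divisible by $p^2$. Conjecture F of \cite{LMNT} predicts that the degrees of these characters detect nilpotency. This is proved in \cite{LMNT,RS} for principal blocks, and in \cite{LMNT} for blocks with a normal defect group. Our main result covers every block of every finite group, provided that $p\ge5$.

\begin{thmA}
Let $p\ge5$ be a prime and let $B$ be a $p$-block of a finite group. Then $B$ is nilpotent if and only if the almost $p$-rational irreducible characters of height zero in $B$ all have the same degree.
\end{thmA}

Conjecture F strengthens a conjecture of Malle and Navarro \cite{MN}, in which all height zero characters are assumed to have the same degree. The quasi-simple case of the latter is due to \cite{MN,Gr,KM1}. We use it for the alternating and sporadic groups and for the exceptional covers.

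Two arguments carry the reduction of Theorem A to quasi-simple groups. The first treats groups without components. It extends scalars in a linear family of commuting operators, and so avoids the orbit problem raised in \cite{MN}. The second treats a component with $m$ conjugates. Since $m!$ is not divisible by the $m$-th power of any prime, equality of degrees in $B$ forces strong divisibility relations between character degrees of the component.

Both arguments work for every prime and do not use the classification of finite simple groups. The classification and the hypothesis $p\ge5$ enter in Section 5. We do not settle Conjecture F for $p=2$ or $p=3$.

Our second result concerns Theorem A of \cite{LMNT}, which is part (a) below under the extra assumption that $\chi_S$ is irreducible. Part (b) addresses the ``going up'' problem of \cite{LMNT}, although it makes no claim about fields of values (for which see \cite{RS}).

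\begin{thmB}
Let $G$ be almost simple with socle $S$, and let $p$ be a prime dividing $|S|$.
\begin{enumerate}
\item[(a)] If $\chi\in\Irr(B_0(G))$ and $S\le U\le G$, then every irreducible constituent of $\chi_U$ lies in $B_0(U)$.
\item[(b)] If $\theta\in\Irr(B_0(S))$ extends to $G$, then it has an extension in $B_0(G)$.
\end{enumerate}
\end{thmB}

\section{Preliminaries}

We use the conventions of \cite{N1}. Until Section 5, the prime $p$ is arbitrary. Let $k=\overline{\FF}_p$ and let $\OO$ be its ring of Witt vectors. Blocks are viewed as $\OO$-algebras, or as idempotents when convenient. We write $v_\ell$ for the $\ell$-adic valuation.

Let $\GG$ be the group of automorphisms of $\QQ^{\rm ab}$ that fix the $p'$-roots of unity and the $p$-th roots of unity. A character is almost $p$-rational if and only if it is $\GG$-fixed. The group $\GG$ acts on the characters of a finite group as a $p$-group. Since $\OO$ is unramified, this action comes from Galois automorphisms over the fraction field of $\OO$, and it preserves each block.

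Let $\Irr_*(B)$ be the set of $\GG$-fixed height zero characters in a block $B$. It is not empty (\cite{BP}, or \cite[Theorem 4.1]{LMNT}). We call $B$ \emph{flat} if all members of $\Irr_*(B)$ have the same degree. The following facts will be used repeatedly. Here $B$ is a block of $G$ with defect group $D$.

\begin{enumerate}
\item[(F1)] A $\GG$-fixed character $\Psi$ with all constituents in $B$ and with $\Psi(1)_p=|G:D|_p$ has a constituent in $\Irr_*(B)$. Likewise, a $\GG$-fixed character of $p'$-degree has a $\GG$-fixed irreducible constituent of $p'$-degree. Both follow by counting $\GG$-orbits.

\item[(F2)] If $B$ is nilpotent, then $B\cong\Mat_d(\OO D)$ for some $d$ \cite{P1}. So $B$ has one irreducible Brauer character, all height zero characters lift it, and $B$ is flat. Nilpotency passes to direct products, to central quotients, to normal subgroups of $p$-power index, and to Brauer correspondents in normalizers of $p$-subgroups.

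\item[(F3)] If all characters in $\Irr(B)$ have the same degree, then $D$ is abelian and the inertial index is $1$, so $B$ is nilpotent \cite[Proposition 1 and Theorem 3]{OT}.

\item[(F4)] Let $B'$ be a block with $B\cong\Mat_d(B')$. The resulting bijection of characters commutes with $\GG$ and multiplies degrees by $d$. Hence $B$ is flat if and only if $B'$ is flat. Also, $B$ is nilpotent if and only if $B'$ is nilpotent \cite[Theorem 8.2]{P2}.

\item[(F5)] Let $M\nor G$ have $p$-power index, and let $\beta$ be a $G$-invariant block of $M$. The height zero characters of the unique block covering $\beta$ are the extensions to $G$ of height zero characters of $\beta$.
\end{enumerate}

\begin{lem}\label{KP}
Suppose that $B$ covers a nilpotent block $b$ of $N\nor G$ with defect group $Q$. Then $B\cong\Mat_d(B')$ for a block $B'$ of a finite group $L$ with the following structure: $L$ has a normal subgroup $Y\times Q$, where $Y$ is a central $p'$-subgroup, and $L/(Y\times Q)\cong G_b/N$.
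\end{lem}

\begin{proof}
Combine the Fong--Reynolds theorem with the theorem of K\"ulshammer and Puig \cite[1.12 and 1.20.3]{KP}. The latter applies to $\OO$ because $k$ is algebraically closed.
\end{proof}

The next lemma is a Galois version of part of \cite[Theorem 4.4]{Mu}.

\begin{lem}\label{up}
Suppose that $B$ covers a $G$-invariant block $\beta$ of $M\nor G$. Let $\xi\in\Irr(\beta)$ have height zero. If $\xi$ has a $\GG$-fixed extension $\psi$ to $MD$, then some member of $\Irr_*(B)$ lies over $\xi$.
\end{lem}

\begin{proof}
Let $H=MN_G(D)$, so that $MD\nor H$. Let $B'$ be the block of $H$ with defect group $D$ that induces $B$. Then $\Br_D(\beta B')=\Br_D(\beta B)\ne0$, so $B'$ covers $\beta$. Only one block of $MD$ covers $\beta$, so some $\eta\in\Irr(B')$ lies over $\psi$. We have $\psi(1)_p=|MD:D|_p$, and $\eta(1)$ divides $|H:MD|\psi(1)$. Thus $\eta$ has height zero.

We claim that $\eta$ is $\GG$-fixed. If $\eta(g)\neq0$, then $g_p\in MD$, so $X=\langle MD,g\rangle$ is a cyclic $p'$-extension of $MD$. For $h\in H$, the set $\Irr(X|\psi^h)$ is $\GG$-stable and is one orbit under multiplication by the $p'$-group $\Irr(X/MD)$. Hence $\GG$ fixes one of its members, and therefore all of them. So $\GG$ fixes $\eta_X$, and the claim follows.

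By \cite[Corollary 6.4]{N1}, the degree of the part of $\eta^G$ in $B$ has $p$-part $\eta^G(1)_p=|G:D|_p$. Now apply (F1).
\end{proof}

\section{A minimal counterexample}

Let $c(G)$ be the product of the orders of the non-abelian composition factors of $G$. It does not increase on passing to subgroups or quotients. In Sections 3--5 we assume that some flat $p$-block is not nilpotent. We choose such a block $B$ of a group $G$ with
\[
(c(G),\,|G:Z|,\,|G|),\qquad\text{where } Z=O_{p'}(Z(G)),
\]
lexicographically minimal. Let $n$ be the common degree of the members of $\Irr_*(B)$, and let $\lambda\in\Irr(Z)$ lie under $B$.

By minimality, $\lambda$ is faithful. By the Fong--Reynolds theorem and (F4), each block of a normal subgroup covered by $B$ is $G$-invariant. Lemma \ref{KP} shows that $O_{p'}(G)=Z$, and that $B$ covers no nilpotent block of a non-solvable normal subgroup.

\begin{pro}\label{comp}
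The group $G$ has a component.
\end{pro}

\begin{proof}
Suppose not, and let $Q=O_p(G)$ and $P\in\Syl_p(G)$. Then $C_G(Q)\le QZ$ and $Q\ne1$. For $PZ\le X\le G$, the set $\Irr(X|\lambda)$ is therefore a single block, of maximal defect. Bars denote images modulo $Q$. All blocks in this proof are assumed to lie over $\lambda$.

Let $U$ be the group of restrictions to $Q$ of the linear characters of $P$ of order dividing $p$. For $u\in U$, the stabilizer $G_u$ contains $PZ$. A suitable power of the transfer from $G_u$ to $P$ gives an extension $\hat u$ of $u$ to $G_u$ with $\hat u^p=1$.

\step1 \emph{Let $u\in U$ and let $e$ be a block of $k\bar G_u$ of maximal defect. Then $e$ is nilpotent, its simple module induces to a simple $k\bar G$-module of dimension $n$, and $ee^g=0$ for $g\in\bar G\setminus\bar G_u$.}

If $\psi\in\Irr_*(e)$, then $(\hat u\psi)^G\in\Irr_*(B)$ by the Clifford correspondence. So $\psi(1)=d$, where $d=n/|G:G_u|$. Thus $e$ is flat, and it is nilpotent by minimality.

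The character $\psi^{\bar G}$ has degree $n$, and by (F1) it has a constituent in $\Irr_*(B)$. Hence it is irreducible. Its block in $\bar G$ is nilpotent by the case $u=1$, so it remains irreducible modulo $p$. Therefore the simple module $M_e$ of $e$ induces to a simple module $M$.

The projective cover of $M_e$ induces to a projective module of dimension $n|\bar P|$ that maps onto $M$. By (F2), this is the projective cover of $M$, and its endomorphism algebra has dimension $|\bar P|$. It follows that
\[
\dim ek\bar Ge=d^2|\bar P|=\dim ek\bar G_u .
\]
So $ege\in k\bar G_u$ for all $g$. Since $ege$ is supported on $\bar G_ug\bar G_u$, it vanishes for $g\notin\bar G_u$.

\step2 \emph{Let $Q\le R\nor P$ and $X=N_G(R)$. If $\chi\in\Irr(X|\lambda)$ is $\GG$-fixed of $p'$-degree, then $\chi^0$ is the only irreducible Brauer character in a block of $\bar X$ of maximal defect.}

By (F1), $\chi_P$ has a $\GG$-fixed linear constituent, so $\chi$ lies over some $u\in U$. Write $\chi=(\hat u\psi)^X$ with $\psi\in\Irr(\bar X_u)$ of $p'$-degree. Let $f$ be the block of $\psi$ in $\bar X_u=N_{\bar G_u}(\bar R)$, and let $e=f^{\bar G_u}$. Step 1 applies to $e$. So $f$ is nilpotent and $\psi^0$ is its irreducible Brauer character.

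Now $f=f\Br_{\bar R}(e)$. Applying $\Br_{\bar R}$ to $ee^g=0$, we get $ff^g=0$ for $g\in\bar X\setminus\bar X_u$. Hence the sum of the conjugates of $f$ is a block of $\bar X$, and induction is a Morita equivalence from $f$ to this block. Since $\chi^0=(\psi^0)^{\bar X}$, the step is proved.

\step3 \emph{We have $N_G(P)=PZ$. In particular, $Q<P$.}

Let $X=N_G(P)$. A $p'$-element of $X$ that centralizes $P/\Phi(P)$ centralizes $Q$, and so lies in $Z$. Thus $\Irr(X/\Phi(P)|\lambda)$ is one block, with inertial quotient $X/PZ$. Its characters are $\GG$-fixed of $p'$-degree. By Step 2 they are irreducible modulo $p$, so they have the same degree because the Brauer graph is connected. Now (F3) gives $X=PZ$. If $Q=P$, then $G=P\times Z$ and $B$ is nilpotent, which is not the case.

\step4 \emph{Let $t\in Z(\bar P)$ have order $p$. Then $\bar G$ has a normal $p$-complement $K$, and $C_K(t)=\bar Z$.}

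Let $R/Q=\langle t\rangle$ and $X=N_G(R)$. Then $X<G$. By Step 3 and Brauer's first main theorem, $\bar X$ has just one block of maximal defect. By Step 2, the block $\Irr(X|\lambda)$ is flat, hence nilpotent. It covers an $X$-invariant block of $C_X(Q)=Z(Q)\times Z$, so $X/C_X(Q)$ is a $p$-group. Thus $X=PZ$ and $C_{\bar G}(t)=\bar P\bar Z$.

Let $T\le\bar P$ with $C_{\bar P}(T)\le T$. Then $t\in T$, so $C_{\bar G}(T)=Z(T)\times\bar Z$. This group has a unique block, which is therefore $N_{\bar G}(T)$-invariant. Together with $T$ it forms a Brauer pair for the block of maximal defect of $\bar G$, and that block is nilpotent. Hence $N_{\bar G}(T)/C_{\bar G}(T)$ is a $p$-group. By Alperin's fusion theorem $\bar P$ controls its own fusion, and $\bar G$ has a normal $p$-complement.

\step5 \emph{We have $C_K(U)=\bar Z$.}

Let $Y$ be the preimage of $C_K(U)\bar P$ in $G$. Let $\nu$ be a linear character of $P$ with $\nu^p=1$, and put $u=\nu_Q$. Then $\hat u$ is defined on $Y$. Also $\nu\hat u^{-1}$ is a character of $\bar P$, so it extends to $\bar Y$. Hence $\nu$ extends to a linear character of $Y$ of order dividing $p$. It follows that $O^p(Y)\cap P\le\Phi(P)$. By Tate's theorem \cite[IV.4.7]{Hu}, $Y$ has a normal $p$-complement. This centralizes $Q$, so it equals $Z$.

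\step6 \emph{The contradiction.}

Let $M$ be the simple right module in the block of maximal defect of $\bar G$. It has dimension $n$, which is prime to $p$, so it is simple as a $kK$-module. In particular, $n^2\le|K:\bar Z|$.

Let $u\in U$. By the Glauberman correspondence, $K_u$ has exactly one $t$-invariant irreducible character over $\lambda$. Its idempotent $e_u\in kK_u$ is the block of maximal defect of $\bar G_u$. By Step 1,
\[
M=\bigoplus_{g\in K_u\backslash K}Me_u^g ,
\]
and $Me_u$ is a simple $kK_u$-module.

We claim that $z_u=\sum_{g\in\bar Z\backslash K_u}t^g$ acts on $M$ as $e_u$. The element $z_u$ commutes with $K_u$ and lies in $(kK_u)t$. So $z_uf=z_uf^t$ for each primitive central idempotent $f$ of $kK_u$, and $z_uf=0$ if $f^t\ne f$. On $Me_u$, the element $z_u$ acts as a scalar. Each $t^g$ is unipotent, so by taking traces this scalar is $|K_u:\bar Z|$. This number is $1$ modulo $p$, because $t$ acts fixed-point-freely on $K_u/\bar Z$. The claim follows.

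Put $V=Q/\Phi(Q)$. View $U$ as a subspace of ${\rm Hom}(V,\FF_p)$, and let $kU$ be its span in $W={\rm Hom}(V,k)$. For $u\in kU$ and $x\in V$, define
\[
\Theta_u(x)=\sum_{g\in\bar Z\backslash K}u^g(x)\,t^g\ \in\ {\rm End}_k(M).
\]
This is linear in $u$ and additive in $x$. Moreover $\Theta_u(x)^h=\Theta_u(x^h)$ for $h\in K\langle t\rangle$. For $u\in U$, the claim gives
\[
\Theta_u(x)=\sum_{g\in K_u\backslash K}u^g(x)\,e_u^g .
\]
By Glauberman's lemma \cite[13.8 and 13.9]{Is}, $Me_u$ is the only summand $Me_u^g$ that is stabilized by $t$. Hence, for $u\in U$ and $x,y\in V$,
\begin{equation}\label{ident}
\Theta_u(x)\Theta_u(y)=\Theta_u(y)\Theta_u(x)
\qquad\text{and}\qquad
\tr\big(t\,\Theta_u(x)\big)=n\,u(x).
\end{equation}
The second identity is linear in $u$, and the first is homogeneous quadratic. A quadratic form is zero if it vanishes on a basis and on all sums of two basis vectors. So \eqref{ident} holds for every $u\in kU$.

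Since $k$ is infinite, we can choose $u\in kU$ with $K_u=C_K(U)=\bar Z$. For $w\in W$, let $M_w$ be the subspace on which each $\Theta_u(x)$ acts as the scalar $w(x)$. These operators commute, so some $M_w$ is non-zero. The group $K\langle t\rangle$ permutes the non-zero $M_w$. As $M$ is a simple $kK$-module, it is their direct sum, and $K$ permutes them transitively.

By Glauberman's lemma, $t$ stabilizes exactly one of them, say $M_w$. Then
\[
\tr\big(t\,\Theta_u(x)\big)=w(x)\dim M_w=n\,w(x)
\]
in $k$, and \eqref{ident} gives $w=u$. Therefore $n\ge|K:K_u|=|K:\bar Z|\ge n^2$. So $K=\bar Z$ and $P\nor G$, contrary to Step 3.
\end{proof}

\section{Components}

Fix a component $S$ of $G$. Let $N$ be the product of its $m$ conjugates, and let $N_0\cong S^m$ be their external direct product. Let $b_N$ be the block of $N$ covered by $B$, and $b$ the block of $S$ covered by $b_N$. Since $b_N$ is not nilpotent, neither is $b$.

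Let $A\le\Aut(S)$ be the group induced by $N_G(S)$, and put $\Omega=A/{\rm Inn}(S)$. The group $A$ fixes $b$. It also centralizes $O_{p'}(Z(S))$, which lies in the cyclic group $Z$.

\begin{pro}\label{cover}
Let $S\nor\tilde S$, where $\tilde S/S$ is an abelian $p'$-group. Suppose that the action of $A$ extends to $\tilde S$, in such a way that the inner automorphism defined by $x\in S$ acts as conjugation by $x$. Then no block of $\tilde S$ covering $b$ is nilpotent.
\end{pro}

\begin{proof}
Suppose that $\tilde b$ is such a nilpotent block. The group $G$ acts on $N_0$ through $A\wr\mathsf S_m$, and so it acts on $\tilde S^m$. The kernel of $N_0\to N$ is central in $\tilde S^m$; let $\tilde N$ be the quotient. Identifying the two copies of $N$ in $\tilde N\rtimes G$, we obtain a group $\hat G=\tilde NG$ with $\tilde N\nor\hat G$ and $\tilde N\cap G=N$. The product of $m$ copies of $\tilde b$ gives a nilpotent block of $\tilde N$ covering $b_N$.

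We now enlarge $\hat G$, by a form of smash product duality, so that $B$ reappears. Identify the cosets of $G$ in $\hat G$ with the abelian $p'$-group $T=\tilde N/N$. Then $\tilde N$ acts on $T$ by translations, and $G$ acts by automorphisms. Let $Z_0$ be the group of $|T|$-th roots of unity. Let $M$ be the group of functions $z\xi$ on $T$, with $z\in Z_0$ and $\xi\in\Irr(T)$, and put $\Gamma=M\rtimes\hat G$.

Evaluation at $1\in T$ is a linear character of the $p'$-group $M$. Its stabilizer in $\Gamma$ is $MG$, and it extends to a character $\varepsilon$ of $MG$ that is trivial on $G$. By the Fong--Reynolds theorem, the characters $(\varepsilon\chi)^\Gamma$ with $\chi\in\Irr(B)$ form a block $B_\Gamma\cong\Mat_{|T|}(B)$. Here $\chi$ is inflated to $MG$.

Since $[M,\tilde N]\le Z_0$, we have $Z_0\times\tilde N\nor\Gamma$. The restriction of $(\varepsilon\chi)^\Gamma$ to $\tilde N$ is $(\chi_N)^{\tilde N}$. So $B_\Gamma$ covers a nilpotent block of $Z_0\times\tilde N$. Lemma \ref{KP} and (F4) now give a flat, non-nilpotent block of a group $L$ with $c(L)\le c(G/N)<c(G)$. This contradicts minimality.
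\end{proof}

Let $R\in\Syl_p(A)$ and $\bar S=S/O_p(Z(S))$.

\begin{defi}
A character $\phi\in\Irr_*(b)$ is \emph{admissible} if it is a character of $\bar S$ and has a $\GG$-fixed extension to a group $X$ with the following properties: $\bar S\nor X$ has $p$-power index, $C_X(\bar S)=Z(\bar S)$, and every element of $R$ acts on $\bar S$ as some element of $X$.
\end{defi}

If $p$ does not divide $|\Omega||Z(S)|$, then every member of $\Irr_*(b)$ is admissible, with $X=S$.

\begin{pro}\label{ratio}
Let $\phi_1$ and $\phi_2$ be admissible.
\begin{enumerate}
\item[(a)] The degree $\phi_1(1)$ divides $|\Omega|\phi_2(1)$.
\item[(b)] Suppose that $Z(S)$ is a $p'$-group and that $\tau$ is a central involution of $\Omega$. If $\phi_1^\tau\ne\phi_1$ or $\phi_2^\tau=\phi_2$, then $\phi_1(1)$ divides $\frac12|\Omega|\phi_2(1)$.
\end{enumerate}
\end{pro}

\begin{proof}
Let $D$ be a defect group of $B$. Put $C=C_G(N)$, $M=NC$, $D_N=D\cap N$ and $D_C=D\cap C$. The block of the central product $M$ covered by $B$ has defect group $D\cap M=D_ND_C$.

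The group $CD/D_N$ contains $C/O_p(Z(N))$ as a normal subgroup of $p$-power index. By (F5), it has a $\GG$-fixed character $\hat\gamma$ whose restriction $\gamma$ to $C$ is irreducible of height zero in the block covered by $B$. We fix $\hat\gamma$.

Let $\phi$ be admissible, with group $X$. Since $Z(\bar S)$ is a $p'$-group, $R$ lifts to $X$, which gives a homomorphism $S\rtimes R\to X$. So $\phi$ has a $\GG$-fixed extension $\hat\phi$ to $S\rtimes R$ that is trivial on every $p$-subgroup centralizing $S$.

In each $D$-orbit of conjugates of $S$, pick a member $S^g$. By Sylow's theorem we may choose $g$ so that $N_D(S^g)$ acts on $S^g$ through $R^g$. Pull $\hat\phi$ back to $N_0\rtimes N_D(S^g)$, tensor induce to $N_0\rtimes D$, and multiply over the orbits. We obtain a $\GG$-fixed character $\hat\theta$ of $N_0\rtimes D$. Its restriction $\theta$ to $N_0$ is an outer product of $m$ conjugates of $\phi$.

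The centralizer of $N_0$ in $N_0\rtimes D$ is $O_{p'}(Z(N_0))\times O_p(N_0\rtimes D)$. In the representation affording $\hat\theta$, the first factor acts through $\lambda$ and the second acts trivially. Hence $\hat\theta$ is a character of $ND/D_C$. Also $\theta$ has height zero in $b_N$.

The product $\hat\theta\hat\gamma$ is a character of $(N\times C)\rtimes D$. We check that it factors through $MD$. If $ycd=1$ with $y\in N$, $c\in C$ and $d\in D$, then $d=d_Nd_C$ with $d_N\in D_N$ and $d_C\in D_C$, and $z=yd_N=(cd_C)^{-1}$ lies in $Z(N)$. The element $(y,c,d)$ acts on the two tensor factors by the scalars $\lambda(z_{p'})$ and $\lambda(z_{p'})^{-1}$, so it acts trivially.

Thus the height zero character $\theta\gamma$ of $M$ has a $\GG$-fixed extension to $MD$. By Lemma \ref{up}, an irreducible character of $G$ of degree $n$ lies over $\theta\gamma$.

\smallskip
(a) Let $\theta_i$ be obtained from $\phi_i$ in this way. Then $n=\phi_i(1)^m\gamma(1)a_i$, where $a_i$ divides $|G:M|$, and $|G:M|$ divides $|\Omega|^mm!$. For every prime $\ell$ we have $v_\ell(m!)<m$. Therefore
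\[
m\big(v_\ell(\phi_1(1))-v_\ell(\phi_2(1))\big)\le v_\ell(a_2)<m\big(v_\ell(|\Omega|)+1\big),
\]
which proves (a).

\smallskip
(b) Let $K\nor G$ consist of the elements that normalize each $S^g$ and act on it through $\langle\tau\rangle^g$ modulo inner automorphisms. Then $K/M$ is abelian, and $|G:K|$ divides $(|\Omega|/2)^mm!$. All members of $\Irr(K|\theta_i\gamma)$ have the same degree $\phi_i(1)^m\gamma(1)f_i$, where $f_i$ divides $|K:M|$. By the argument for (a), it is enough to show that $f_2$ divides $f_1$.

If $\phi_1^\tau\ne\phi_1$, then $\theta_1\gamma$ has stabilizer $M$ in $K$, so $f_1=|K:M|$. We may therefore assume that $\tau$ fixes both $\phi_i$.

Let $\alpha\in A$ represent $\tau$, and let $x\in S$ induce $\alpha^2$. Then $x^\alpha\in xZ(S)$. In a representation affording $\phi_1$, take a matrix that realizes $\alpha$. Its square is a scalar multiple of the matrix of $x$, so it commutes with that matrix. As $\lambda$ is faithful, we get $x^\alpha=x$. Hence there is a group $\tilde S=S.2$ that induces $\tau$, and both $\phi_i$ extend to it.

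Let $\tilde N$ be the corresponding central product of $m$ copies of $\tilde S$, so that $C_{\tilde N}(N)=Z(N)$. Let $\rho_i$ be a representation of $\tilde N$ extending $\theta_i$. For $y$ in a transversal of $N$ in $K$, choose $\tilde y\in\tilde N$ acting on $N$ as $y$ does, with $\tilde1=1$. Put $\mathcal P_i(xy)=\rho_i(x\tilde y)$ for $x\in N$.

Then $\mathcal P_1$ and $\mathcal P_2$ are projective representations of $K$ associated with $\theta_1$ and $\theta_2$. Their factor sets are equal, and they take the same scalar values on $C$, because both are read off from $\lambda$. So $\mathcal P_1\otimes\mathcal Q\mapsto\mathcal P_2\otimes\mathcal Q$ defines a bijection $\Irr(K|\theta_1\gamma)\to\Irr(K|\theta_2\gamma)$ that multiplies degrees by $\theta_2(1)/\theta_1(1)$. Thus $f_1=f_2$.
\end{proof}

\begin{cor}\label{two}
Suppose that $p$ is odd, $Z(S)$ is a $p'$-group, $|\Omega|\le2$, and $b$ is not flat. Then $|\Omega|=2$, and there is an integer $d$ such that the members of $\Irr_*(b)$ have degree $2d$ if they are $\Omega$-invariant and degree $d$ otherwise. Moreover, $b$ is covered by a flat, non-nilpotent block $\tilde b$ of a group $\tilde S=S.2$ inducing $A$.
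\end{cor}

\begin{proof}
By Proposition \ref{ratio}(a), $|\Omega|=2$ and the degrees that occur are $d$ and $2d$ for some $d$. Part (b) shows that those of degree $2d$ are invariant and those of degree $d$ are not. Since an invariant character exists, the proof of (b) provides $\tilde S$. Let $\tilde b$ cover $b$. As $p$ is odd, each member of $\Irr_*(\tilde b)$ lies over a member of $\Irr_*(b)$, and so has degree $2d$. Finally, $\tilde b$ is not nilpotent by Proposition \ref{cover}.
\end{proof}

\section{Proof of Theorem A}

From now on $p\ge5$. We go through the possibilities for $S$, using the classification of finite simple groups.

\begin{pro}\label{nonlie}
The group $S$ is a central quotient of $H=\bH^F$, where $\bH$ is a simple, simply connected algebraic group and $F$ is a Steinberg endomorphism.
\end{pro}

\begin{proof}
Otherwise $S$ is an exceptional covering group, or $S/Z(S)$ is sporadic, the Tits group, or alternating of degree at least $7$. Then $Z(S)$ is a cyclic $p'$-group centralized by $A$. The action of the outer automorphisms on the multipliers \cite{At} gives $|\Omega|\le2$, unless $S=2.L_3(4)$ and $|\Omega|=4$. In that case $p\in\{5,7\}$, and the unique faithful block of positive defect contains rational characters of degrees $36$ and $64$. This contradicts Proposition \ref{ratio}(a).

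All irreducible characters of $S$ are almost $p$-rational. For the alternating groups and their double covers, the values lie in a compositum of quadratic fields. In the other cases, elements of order $p^2$ occur only for $p=5$ and $S/Z(S)\in\{HN,Ly,B,M\}$, where we refer to \cite{At}.

A block of a quasi-simple group whose height zero characters have equal degrees is nilpotent \cite[Theorem 1.5]{KM1}; for our groups this comes from \cite{MN,Gr}. So $b$ is not flat, and Corollary \ref{two} applies. All height zero characters of $\tilde b$ then have the same degree. If the defect groups were abelian, then every character in $\tilde b$ would have height zero \cite[Theorem 1.1]{KM1}, and $\tilde b$ would be nilpotent by (F3). So they are non-abelian. Also $b$ is not principal, since $1_S$ is invariant and has odd degree.

Assume that $S/Z(S)$ is not alternating. The groups with $|\Omega|=2$ and non-abelian Sylow $p$-subgroups are $HS$, $2.HS$, $McL$, $HN$ for $p=5$, and $He$, $O'N$, $Fi_{24}'$ for $p=7$. The non-principal $5$-blocks of $HN$ have abelian defect groups \cite{LNR}. In the other groups, a Sylow $p$-subgroup $P$ has order $p^3$ and $C_S(P)=Z(P)Z(S)$. This leaves only the faithful $5$-block of maximal defect of $2.HS$. It contains characters of degrees $56$ and $176$, contrary to Corollary \ref{two}.

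So $\tilde S$ is a symmetric group or a double cover of one, and $\tilde b$ has weight $w\ge p$. For the symmetric group, \cite[Proposition 9.2]{MN} gives two height zero characters of different degrees in $\tilde b$. For a spin block we use a comparison of the kind made in \cite{Gr}.

Let $\kappa$ be the $\bar p$-core of $\tilde b$. For $0<j<p$, let $n_j$ be the number of parts of $\kappa$ congruent to $j$ modulo $p$. Put $e_j=j+p(n_j-n_{p-j})$, so that $e_j+e_{p-j}=p$. If $e_i>p$, let $\kappa_i$ arise from $\kappa$ by replacing the part $e_i-p$ with $e_i+(w-1)p$. If $p/2<e_i<p$, let $\kappa_i$ arise by adjoining the parts $p-e_i$ and $e_i+(w-1)p$. In both cases Schur's degree formula telescopes. The spin characters labelled by $\kappa_i$ have height zero and degree $c/h_i$, where $c$ does not depend on $i$ and
\[
h_i=\prod_{a=0}^{w-1}\Big((e_i+ap)\,|2e_i+(a-2)p|\prod_{j\ne i,\,p-i}|e_i+ap-e_j|\Big).
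\]

Let $e_i>e_{i'}$ be the two largest of the $e_j$. Then $e_{i'}\ge p-2>p/2$. Compare $h_i$ and $h_{i'}$ factor by factor, matching $j=i',p-i'$ in $h_i$ with $j=i,p-i$ in $h_{i'}$. The factors $e_i+ap$ are strictly larger in $h_i$. All the others are at least as large, with one exception: if $e_{i'}=p-2$ and $e_i=p\pm1$, then $|2e_i-2p|$ is half of $|2e_{i'}-2p|$. This loss is made up by the factor $|e_i-e_{p-3}|$ if $p\ge7$, and by the factor $|2e_i-p|$ if $p=5$. So $h_i>h_{i'}$, a contradiction.
\end{proof}

Write $S=H/Y$. Let $q=r^f$, with $r$ prime, be the size of the field of definition of $H$. For the Suzuki and Ree groups we take $f$ odd. We refer to \cite{GM} for the character theory of $H$.

\begin{pro}\label{defining}
We have $r\ne p$.
\end{pro}

\begin{proof}
Suppose that $r=p$. Then $b$ has maximal defect, and it contains all characters of $p'$-degree over some $\zeta\in\Irr(Z(H))$. After conjugating by an automorphism, we may assume that $R$ is induced by $S\langle F_1\rangle$. Here $F_1$ is a Frobenius endomorphism that fixes $\zeta$ and $Y$, and $F=F_1^{p^a}$. Write $q=q_1^{p^a}$.

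The character $\zeta$ corresponds to a coset of $[H^*,H^*]$ in the dual group $H^*$. Let $\Sigma$ be the set of $F_1$-fixed semisimple elements in this coset. An $F_1$-stable maximal torus meets the coset in an $F_1$-stable set of $p'$-size, so it meets $\Sigma$.

For $s\in\Sigma$, the semisimple characters in $\EE(H,s)$ have degree $|H^*:C_{H^*}(s)|_{p'}$, and their number is prime to $p$. So one of them, say $\phi_s$, is fixed by $F_1$ and $\GG$. Its extension to $S\langle F_1\rangle$ with trivial determinant \cite[8.16]{Is} is $\GG$-fixed. Thus $\phi_s$ is admissible.

If $\zeta=1$, then $\Sigma$ contains $1$ and some $s\neq1$. By Proposition \ref{ratio}(a), $\phi_s(1)$ divides $|\Out(S)|$. This contradicts the lower bounds for non-trivial degrees in \cite{LS}. So $\zeta\ne1$ and $1\notin\Sigma$.

If $H=SL_2(q)$, the two classes of tori give an admissible degree $q+1$ or $(q+1)/2$, and another one $q-1$ or $(q-1)/2$. Then the odd one of the numbers $(q\pm1)/2$ divides $f$, which is impossible.

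In the remaining cases we will find an integer $d\ge3$ and an element $s\in\Sigma$ such that:
\begin{itemize}
\item $p\nmid d$, and the cyclotomic polynomial $\Phi_d$ divides the order polynomial of $H$;
\item a primitive prime divisor $\ell$ of $p^{fd}-1$ does not divide $|C^\circ_{\bH^*}(s)^F|$.
\end{itemize}
This suffices. Indeed, $\ell\equiv1\pmod{fd}$ and $\ell\nmid q^2-1$. So $\ell\nmid|\Out(H)|$ and $\phi_s(1)_\ell=|H|_\ell$. Since $p\nmid d$, a $\Phi_d$-torus for $F_1$ is also a $\Phi_d$-torus for $F$. Hence some $s'\in\Sigma$ lies in a torus of $H^*$ of order divisible by $\ell$. Then $\phi_{s'}(1)_\ell<\phi_s(1)_\ell$, contrary to Proposition \ref{ratio}(a).

Let $H=SL_l^\epsilon(q)$ with $l\ge3$. Since $q_1-\epsilon\ge4$, the set $\Sigma$ contains the image $s$ of a matrix ${\rm diag}(x,y,1,\dots,1)$ with $x,y\neq1$ of order dividing $q_1-\epsilon$. Its connected centralizer lies in the image of $GL_2\times GL_{l-2}$. Choose $j\in\{l-1,l\}$ with $j\ge3$ and $p\nmid j$. Then choose $d$ so that $\epsilon q$ has order $j$ modulo $\ell$.

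For the other types, take $s\in\Sigma$ in a maximally split torus. Then $C^\circ_{\bH^*}(s)$ is a proper subgroup containing this torus. The order formulas show that the following values of $d$ work, if they are prime to $p$.
\[
\begin{array}{c|cccc}
\text{type}&B_l,\ C_l,\ {}^2D_l&D_l&E_6,\ {}^2E_6&E_7\\ \hline
d&2l&2l-2&12&18
\end{array}
\]
If $p$ divides the listed value, then $H$ is classical of rank $l\ge5$, and we use $d-2$ instead. This works unless $C^\circ_{\bH^*}(s)$ has a factor of type $B$, $C$ or $D$ of rank at least $l-1$. In that case, choose an $F_1$-fixed root $\alpha=\varepsilon_i-\varepsilon_j$ of this factor and $x\in\FF_{q_1}\setminus\{0,\pm1\}$. Replace $s$ by $s\alpha^\vee(x)\in\Sigma$. The factors of type $B$, $C$ or $D$ in the new centralizer have rank at most $l-2$, as required.
\end{proof}

For $r\ne p$ we compare the $r$-parts of unipotent degrees. This idea is from \cite{MN}, but we need a quantitative form of it. As usual, $a(\psi)$ is the order of vanishing at $0$ of the degree polynomial of a unipotent character $\psi$.

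\begin{lem}\label{unip}
Let $K$ be a finite reductive group of simple adjoint type over a field of size $q_0=r^{f_0}$, where $r\ne p$. Let $\beta$ be a unipotent $p$-block of $K$ of positive defect. Then there are $p$-rational unipotent characters $\psi_+,\psi_-$ in $\beta$, whose degrees have the least $p$-part among the unipotent characters in $\beta$, such that one of the following holds.
\begin{enumerate}
\item[(i)] $v_r(\psi_-(1))-v_r(\psi_+(1))\ge2f_0$.
\item[(ii)] $K$ has type $A_1$, $\psi_+$ is trivial and $\psi_-$ is the Steinberg character.
\end{enumerate}
\end{lem}

\begin{proof}
The unipotent blocks are described in \cite{BMM,CE1,E1}. By \cite{Ge}, the only unipotent characters that are not $p$-rational are the four characters $E_8[\zeta_5^j]$ for $p=5$. They have $a$-value $16$, and we will not choose them.

Let $K$ be classical. The unipotent characters in $\beta$ are obtained from a fixed core $\kappa$ by adding $w\ge1$ hooks, or cohooks, of a fixed length $d$. By the hook formulas, the $p$-part of the degree is a constant divided by the $p$-part of the product of the hook lengths of the $d$-quotient. This product divides $w!$. So the $p$-part of the degree is least when the quotient is a single row or column, which will be the case for $\psi_\pm$.

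In types $A$ and ${}^2A$, let $\kappa$ have $\nu$ parts. Add $wd$ boxes to its first row to get $\psi_+$, and to its first column to get $\psi_-$. Then $a(\psi_-)-a(\psi_+)=\binom{wd}2+wd\nu$. Here $wd\ge2$, and the difference is at least $3$ unless $K$ has type $A_1$.

In the other classical types, $\kappa$ is a symbol. Let $y$ be the least non-negative integer that is missing from one of its rows. After a shift we may assume that $y\ge wd$. Let $\nu$ be the number of entries that are at least $y$. To get $\psi_+$, increase a largest entry by $wd$. To get $\psi_-$, move an entry $y-wd$ to the vacant position $y$. For cohooks the entry changes row when $w$ is odd.

Up to a constant, the $a$-value is the sum of $\min(x,x')$ over all pairs of entries. Hence
\[
a(\psi_-)-a(\psi_+)=wd\,(wd-1+\nu).
\]
This is at least $3$, since smaller values occur only in rank $1$ and in type $D_2$. Each of the two symbols has either $0$ or $2$ more unrepeated entries than $\kappa$. So the denominators of their degree polynomials differ by a factor of at most $2$. The difference in (i) is therefore at least $3f_0-1\ge2f_0$.

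Now let $K$ be exceptional. Then $\beta$ contains the constituents of $R_L^K(\mu)$ for a unipotent $e$-cuspidal pair $(L,\mu)$ with $L\ne K$. If $L$ is a torus, take the trivial and Steinberg characters. Otherwise, the tables in \cite{BMM} show that the relative Weyl group is a $p'$-group. So $\beta$ has abelian defect groups and all its characters have height zero. For ${}^2F_4$, the block then has two unipotent characters, and the $2$-parts of their degrees differ by the factor $q_0^6$.

The other types with $L$ not a torus are $F_4$, ${}^{(2)}E_6$, $E_7$ and $E_8$. The same tables give
\[
a(\mu)\le1,\ 4,\ 7,\ 11
\]
respectively. Since $R_L^K(\mu)$ has degree polynomial $\pm|K:L|_{r'}\mu(1)$, it has a constituent $\psi_+$ with $a(\psi_+)\le a(\mu)$. The Alvis--Curtis dual of $\mu$ is also $e$-cuspidal. Applying the same argument to it, we find a constituent $\psi_-$ of $R_L^K(\mu)$ whose dual satisfies the displayed bound. By \cite[\S13.9]{Ca}, this forces
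\[
a(\psi_-)\ge13,\ 13,\ 16,\ 26
\]
respectively. The denominators of the degree polynomials divide $120$. So the difference in (i) is at least $9f_0-3$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Nilpotent blocks are flat by (F2). If the converse fails, then by Propositions \ref{comp}, \ref{nonlie} and \ref{defining} a minimal counterexample has a component $S=H/Y$ with $r\ne p$.

Let $\bH\le\tilde\bH$ be a standard regular embedding, so that $\Aut(H)$ acts on $\tilde H=\tilde\bH^F$. Let $H_p/H$ and $H_{p'}/H$ be the $p$-part and the $p'$-part of the abelian $r'$-group $\tilde H/H$. Let $b_H$ be the block of $H$ that dominates $b$, and let $\tilde b$ be a block of $\tilde H$ covering $b_H$. Then $\tilde b$ lies in $\EE_p(\tilde H,s)$ for a semisimple $p'$-element $s$. Put $\bC=C_{\tilde\bH^*}(s)$, a connected group, and $C=\bC^F$. We need three facts.

\begin{enumerate}
\item[(L1)] There is a Jordan decomposition $\EE(\tilde H,s)\to\EE(C,1)$ that matches the partitions of the two sets into $p$-blocks. See \cite{CE2,E2} and \cite[Theorem 1 and \S3]{KM2}, and \cite{BM} for the Suzuki and Ree groups.
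\item[(L2)] A character in $\EE(\tilde H,s)$ is $p$-rational if its Jordan correspondent is. For good $p$ this follows from the basic set theorem \cite{GH}, and for $E_8$ with $p=5$ from \cite{SV}.
\item[(L3)] The set $\Irr(\tilde b)\cap\EE(\tilde H,s)$ contains a character of height zero.
\end{enumerate}

For good $p$, (L3) also follows from \cite{GH}: on $p$-regular elements, each character in $\tilde b$ is an integral combination of members of this set. Let $H=E_8(q)$ and $p=5$. If $s=1$, then $\tilde b$ is principal or has abelian defect groups \cite{E1}, and (L3) holds. If $s\ne1$ and $t\in C$ is a non-trivial $5$-element, then $st$ is not isolated, as its order exceeds $6$. So $\EE(\tilde H,st)$ is obtained by Lusztig induction from a proper Levi subgroup, for which $5$ is good. Lusztig induction commutes with restriction to $p$-regular elements, and the same argument applies.

\step1 \emph{Passing from $\tilde H$ to $S$.}

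Multiplication by a non-trivial linear character of $p$-power order fixes no member of $\EE(\tilde H,s)$. So $H_p$ fixes the constituents of these characters on $H$, and hence it fixes $b_H$. After conjugating by an automorphism, we may therefore assume that $R$ is induced by $H_p\langle F_1\rangle$, where $F_1$ is a field automorphism of $p$-power order that fixes $b_H$ and $Y$. The number of blocks of $\tilde H$ covering $b_H$ is prime to $p$. So we may take $\tilde b$ to be $F_1$-stable.

Let $\chi\in\Irr(\tilde b)$ have height zero and be trivial on $O_p(Z(\tilde H))$. Suppose that it has a $\GG$-fixed extension to $\tilde H\langle F_1\rangle$. We claim that some constituent of $\chi_H$ is admissible.

Restrict the extension to $H_p\langle F_1\rangle$ and take the part lying over $b_H$. Its degree is $\chi(1)$ divided by a $p'$-number. Since $H_p$ fixes $b_H$, the height zero degrees in $\tilde b$ and in $b_H$ have the same $p$-part. By (F1) and (F5), this part has a $\GG$-fixed constituent that extends a height zero character of $b_H$. The claim follows, with $X=H_p\langle F_1\rangle/YO_p(Z(\tilde H))$.

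\step2 \emph{Two characters of $\tilde b$.}

By (L1), $\tilde b$ corresponds to a unipotent block of $C$. This is given by a unipotent block $\beta_i$ of each adjoint simple factor $K_i$ of $C$. Each $K_i$ is defined over an extension of $\FF_q$.

Suppose that every $\beta_i$ has defect zero. By (L3), the defect groups of $\tilde b$ have order $|Z^\circ(\bC)^F|_p$. The centralizer of $Z^\circ(\bC)$ is a Levi subgroup containing $\bC$. By \cite{BR}, Lusztig induction gives a Morita equivalence between $\tilde b$ and a block of the dual Levi subgroup. Comparing orders, the latter block has a central defect group. So all characters in $\tilde b$ have the same degree, and $\tilde b$ is nilpotent by (F3). By (F2), $b$ is then covered by a nilpotent block of $H_{p'}/Y$. This contradicts Proposition \ref{cover}.

So some $\beta_i$ has positive defect. For each such $i$ take the characters $\psi_\pm$ of Lemma \ref{unip}, and for each other $i$ take the only character in $\beta_i$. Let $\chi_\pm\in\Irr(\tilde b)$ be the Jordan correspondents of the two products. They have height zero by (L3), and they are $p$-rational by (L2). They are trivial on $O_p(Z(\tilde H))$ because $s$ is a $p'$-element.

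We can choose them to be $F_1$-invariant. Indeed, $F_1$ acts on the Deligne--Lusztig characters attached to $s$ through an automorphism $\sigma$ of $C$, which we may take to have $p$-power order. A unipotent character of a classical factor is determined by its multiplicities in the Deligne--Lusztig characters. For an exceptional factor, of which there is at most one, these multiplicities leave at most four possibilities \cite[\S\S4.4, 4.5]{GM}. Since $\tilde b$ is $F_1$-stable, $\sigma$ therefore permutes the blocks $\beta_i$ of the classical factors.

Automorphisms of a simple factor have orbits of length at most $3$ on its unipotent characters \cite[\S4.5]{GM}. So a power of $\sigma$ that stabilizes a factor fixes all its unipotent characters, and we may choose the two products to be $\sigma$-invariant. Then $F_1$ permutes the at most four characters with the same multiplicities as $\chi_\pm$. As $p\ge5$, it fixes them.

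By \cite[6.30]{Is}, $\chi_\pm$ have $p$-rational extensions to $\tilde H\langle F_1\rangle$. Step 1 gives admissible constituents $\phi_\pm$ of $(\chi_\pm)_H$. Put $\delta=v_r(\chi_-(1))-v_r(\chi_+(1))$. Since $|\tilde H:H|$ is prime to $r$, Proposition \ref{ratio}(a) gives
\[
\delta\le v_r(|\Omega|)\le v_r(f)+1\le f .
\]
By Lemma \ref{unip}, exactly one $\beta_i$ has positive defect, its factor has type $A_1$ over $\FF_q$, and $\delta=f$. In particular $p$ divides $q^2-1$, so $q\ge4$. Equality throughout the display requires $q\in\{2,3,4\}$. Hence $q=4$, $p=5$ and $4$ divides $|\Omega|$. Moreover $\Irr(\tilde b)\cap\EE(\tilde H,s)=\{\chi_+,\chi_-\}$ and $\chi_-(1)=4\chi_+(1)$.

\step3 \emph{The case $q=4$, $p=5$.}

First let $H=SU_l(4)$ with $l\geq3$, and $\tilde H=GU_l(4)$. Here $F_1=1$. Since $5$ divides $q+1$, the set $\EE_5(\tilde H,s)$ is a single block, and $C$ is the product of $GU_2(4)$ and a torus. Let $t\in SU_2(4)\le C$ have order $5$. The semisimple character in $\EE(\tilde H,st)$ has degree $3\chi_+(1)$, so it has height zero. It is $\GG$-fixed, and it is trivial on $Z(\tilde H)$ because $\det t=1$. By Step 1 it has an admissible constituent. Since $3$ divides neither $|\tilde H:H|$ nor $|\Omega|$, this contradicts Proposition \ref{ratio}(a).

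In all other cases, $\Out(H)$ is $C_4$, $C_2\times C_2$ or $\mathsf S_3\times C_2$, and $|Z(H)|$ divides $3$. So $\Omega$ has a central involution $\tau$, and all members of $\Irr_*(b)$ are admissible. The number of constituents of $(\chi_+)_H$ in $b_H$ is $1$ or $3$, and they are $\GG$-fixed. Among the characters of $b_H$ in series of $5'$-elements, they are those whose degree has the smaller $2$-part. Hence $\tau$ permutes them, and we may choose $\phi_+$ to be $\tau$-invariant. Proposition \ref{ratio}(b) now implies that $8$ divides $|\Omega|$. This contradiction completes the proof.
\end{proof}

\section{Proof of Theorem B}

In this section $p$ is again arbitrary, and $G$ is any finite group. The first part of the next lemma sharpens \cite[Theorem C]{LMNT}, using the same tools.

\begin{lem}\label{AD}
Let $N\nor G$, $Q\in\Syl_p(N)$ and $V=NC_G(Q)$. Suppose that $V/N$ has a normal $p$-complement $W/N$.
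\begin{enumerate}
\item[(a)] If $\chi\in\Irr(B_0(G))$ and $N\le U\le G$, then all irreducible constituents of $\chi_U$ lie in $B_0(U)$.
\item[(b)] Let $\theta\in\Irr(B_0(N))$ extend to $G$. Assume either that $G/N$ has abelian Sylow subgroups, or that $\theta$ has an extension in $B_0(U)$ for every $p'$-subgroup $U/N$ of $G/N$. Then $\theta$ has an extension in $B_0(G)$.
\end{enumerate}
\end{lem}

\begin{proof}
By the Frattini argument, $V$ and $W$ are normal in $G$. By the Alperin--Dade theorem, restriction is a bijection $\Irr(B_0(W))\to\Irr(B_0(N))$.

Let $N\le U\le G$. The index of $W\cap U$ in $V\cap U$ is a power of $p$. Also $V\cap U$ contains the centralizer in $U$ of each of its Sylow $p$-subgroups. By Brauer's third main theorem, $B_0(U)$ is the only block of $U$ that covers $B_0(W\cap U)$.

(a) The constituents of $\chi_W$ lie in $B_0(W)$, so they restrict irreducibly to $W\cap U$. As $|W:W\cap U|$ is prime to $p$, these restrictions lie in $B_0(W\cap U)$ by \cite[Lemma 2.1]{LMNT}. Now use the previous paragraph.

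(b) Let $\hat\theta$ be the extension of $\theta$ in $B_0(W)$. It is $G$-invariant, and it suffices to extend it to $G$. An extension of $\theta$ to $G$ restricts to $\hat\theta\mu$, where $\mu$ is a $G$-invariant linear character of $W/N$. If $G/N$ has abelian Sylow subgroups, then $\mu$ extends to $G$, and so does $\hat\theta$.

In the other case, let $U/W$ be a Sylow $\ell$-subgroup of $G/W$. If $\ell=p$, then $\mu$ extends to $U$ because it has $p'$-order, and so $\hat\theta$ extends to $U$. If $\ell\neq p$, then $\hat\theta$ extends to $U$ by hypothesis. Hence $\hat\theta$ extends to $G$ by \cite[11.31]{Is}.
\end{proof}

\begin{proof}[Proof of Theorem B]
By \cite[Theorem B]{LMNT}, the hypothesis of Lemma \ref{AD} holds for $N=S$. This gives (a). It also gives (b) when $\Out(S)$ is abelian. If $S$ is of Lie type in characteristic $p$, then $W=S$, and every extension of $\theta$ lies in $B_0(G)$. So let $S$ be of Lie type in another characteristic. By Lemma \ref{AD}(b), we may assume that $G/S$ is a $p'$-group.

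Write $\Aut(S)=I\rtimes E$, where $I$ consists of the inner-diagonal automorphisms and $E$ of the graph and field automorphisms. We use condition $A(\infty)$, whose proof was completed in \cite{Sp}. It says that, after conjugating by an element of $I$, we have $\Aut(S)_\theta=I_\theta E_\theta$ and $\theta$ extends to $SE_\theta$.

Let $J/S=O_{p'}(I/S)$. A non-trivial linear character of $I$ of $p'$-order lies in the Lusztig series of a non-trivial $p'$-element, so it is not in $B_0(I)$. Hence multiplication by a non-trivial member of $\Irr(J/S)$ moves $B_0(J)$. It follows that exactly one $\eta\in\Irr(B_0(J))$ lies over $\theta$, and that $\eta_S=\theta$. In particular, $\eta$ is $E_\theta$-invariant.

Let $E'\le E_\theta$ be the image of $G$ in $E$. It is a $p'$-group. By the Schur--Zassenhaus theorem, after conjugating by an element of $I_\theta$ we have $G\le JE'$. Restriction is a bijection $\Irr(JE'|\eta)\to\Irr(SE'|\theta)$ by \cite[Lemma 6.8]{N2}, so $\eta$ extends to $JE'$. The Sylow subgroups of $E'$ are abelian. Lemma \ref{AD}(b), applied to $J\nor JE'$, gives an extension of $\eta$ in $B_0(JE')$. Its restriction to $G$ lies in $B_0(G)$ by (a).
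\end{proof}

\begin{thebibliography}{LMNT}

\bibitem[At]{At} J. H. Conway, R. T. Curtis, S. P. Norton, R. A. Parker, R. A. Wilson, \emph{Atlas of Finite Groups}, Clarendon Press, 1985.

\bibitem[BR]{BR} C. Bonnaf\'e, R. Rouquier, Cat\'egories d\'eriv\'ees et vari\'et\'es de Deligne--Lusztig, \emph{Publ. Math. IH\'ES} 97 (2003).

\bibitem[BMM]{BMM} M. Brou\'e, G. Malle, J. Michel, Generic blocks of finite reductive groups, \emph{Ast\'erisque} 212 (1993).

\bibitem[BM]{BM} M. Brou\'e, J. Michel, Blocs \`a groupes de d\'efaut ab\'eliens des groupes r\'eductifs finis, \emph{Ast\'erisque} 212 (1993).

\bibitem[BP]{BP} M. Brou\'e, L. Puig, A Frobenius theorem for blocks, \emph{Invent. Math.} 56 (1980).

\bibitem[CE1]{CE1} M. Cabanes, M. Enguehard, On unipotent blocks and their ordinary characters, \emph{Invent. Math.} 117 (1994).

\bibitem[CE2]{CE2} M. Cabanes, M. Enguehard, On blocks of finite reductive groups and twisted induction, \emph{Adv. Math.} 145 (1999).

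\bibitem[Ca]{Ca} R. W. Carter, \emph{Finite Groups of Lie Type}, Wiley, 1985.

\bibitem[E1]{E1} M. Enguehard, Sur les $l$-blocs unipotents des groupes r\'eductifs finis quand $l$ est mauvais, \emph{J. Algebra} 230 (2000).

\bibitem[E2]{E2} M. Enguehard, Towards a Jordan decomposition of blocks of finite reductive groups, arXiv:1312.0106.

\bibitem[Ge]{Ge} M. Geck, Character values, Schur indices and character sheaves, \emph{Represent. Theory} 7 (2003).

\bibitem[GH]{GH} M. Geck, G. Hiss, Basic sets of Brauer characters of finite groups of Lie type, \emph{J. Reine Angew. Math.} 418 (1991).

\bibitem[GM]{GM} M. Geck, G. Malle, \emph{The Character Theory of Finite Groups of Lie Type}, Cambridge University Press, 2020.

\bibitem[Gr]{Gr} J.-B. Gramain, On a conjecture of G. Malle and G. Navarro on nilpotent blocks, arXiv:1011.2789.

\bibitem[Hu]{Hu} B. Huppert, \emph{Endliche Gruppen I}, Springer, 1967.

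\bibitem[Is]{Is} I. M. Isaacs, \emph{Character Theory of Finite Groups}, Academic Press, 1976.

\bibitem[KM1]{KM1} R. Kessar, G. Malle, Quasi-isolated blocks and Brauer's height zero conjecture, \emph{Ann. of Math.} 178 (2013).

\bibitem[KM2]{KM2} R. Kessar, G. Malle, Jordan correspondence and block distribution of characters, arXiv:2311.13510.

\bibitem[KP]{KP} B. K\"ulshammer, L. Puig, Extensions of nilpotent blocks, \emph{Invent. Math.} 102 (1990).

\bibitem[LS]{LS} V. Landazuri, G. M. Seitz, On the minimal degrees of projective representations of the finite Chevalley groups, \emph{J. Algebra} 32 (1974).

\bibitem[LNR]{LNR} K. Lux, F. Noeske, A. J. E. Ryba, The $5$-modular characters of the sporadic simple Harada--Norton group $HN$ and its automorphism group $HN.2$, \emph{J. Algebra} 319 (2008).

\bibitem[LMNT]{LMNT} R. Lyons, J. M. Mart\'inez, G. Navarro, P. H. Tiep, Principal blocks, irreducible restriction, fields and degrees, arXiv:2507.22503.

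\bibitem[MN]{MN} G. Malle, G. Navarro, Blocks with equal height zero degrees, \emph{Trans. Amer. Math. Soc.} 363 (2011).

\bibitem[Mu]{Mu} M. Murai, Block induction, normal subgroups and characters of height zero, \emph{Osaka J. Math.} 31 (1994).

\bibitem[N1]{N1} G. Navarro, \emph{Characters and Blocks of Finite Groups}, Cambridge University Press, 1998.

\bibitem[N2]{N2} G. Navarro, \emph{Character Theory and the McKay Conjecture}, Cambridge University Press, 2018.

\bibitem[NT]{NT} G. Navarro, P. H. Tiep, Degrees of rational characters of finite groups, \emph{Adv. Math.} 224 (2010).

\bibitem[OT]{OT} T. Okuyama, Y. Tsushima, Local properties of $p$-block algebras of finite groups, \emph{Osaka J. Math.} 20 (1983).

\bibitem[P1]{P1} L. Puig, Nilpotent blocks and their source algebras, \emph{Invent. Math.} 93 (1988).

\bibitem[P2]{P2} L. Puig, \emph{On the Local Structure of Morita and Rickard Equivalences between Brauer Blocks}, Birkh\"auser, 1999.

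\bibitem[RS]{RS} L. Ruhstorfer, A. A. Schaeffer Fry, Galois automorphisms and blocks covering unipotent blocks, arXiv:2602.14902.

\bibitem[Sp]{Sp} B. Sp\"ath, Extensions of characters in type D and the inductive McKay condition, II, \emph{Invent. Math.} (2025).

\bibitem[SV]{SV} B. Srinivasan, C. R. Vinroot, Galois group action and Jordan decomposition of characters of finite reductive groups with connected center, \emph{J. Algebra} 558 (2020).

\end{thebibliography}

\end{document}
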